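# Smooth Fueter maps into compact hyperkähler manifolds can form non-removable singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact simply connected hyperkähler 12-manifold and a sequence of smooth Fueter maps into it that converges, without loss of energy, to a map with a non-removable point singularity. Thus the second source of non-compactness in Walpuski's theorem does occur. It also follows that strongly approximable triholomorphic maps can be singular in codimension three, which answers a question of Bellettini and Tian in the negative.

## 1. Introduction

A map $u$ from a domain in $\mathbb R^3$ to a hyperkähler manifold $(N,g,I_1,I_2,I_3)$ is a *Fueter map* if
$$\mathfrak Fu:=I_1\partial_1u+I_2\partial_2u+I_3\partial_3u=0 .$$
Extended constantly in a fourth variable, it is a triholomorphic map on a domain in $\mathbb H$.

### Previous results

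Let $N$ be compact. Walpuski [W, Theorem 1.9] proved that solutions of the perturbed Fueter equation with bounded energy subconverge smoothly outside a set $\Gamma\cup\operatorname{sing}(u)$. Holomorphic spheres bubble off along $\Gamma$, and $\operatorname{sing}(u)$ is the set of non-removable singularities of the limit. Bubbling does occur [HNS]. To our knowledge, no example with $\operatorname{sing}(u)\neq\emptyset$ was known.

Bellettini and Tian [BT] studied triholomorphic $W^{1,2}$ maps into compact simply connected $N$ satisfying
$$d(u^*\alpha)=0\quad\text{for every closed 2-form }\alpha\text{ on }N.\tag{1}$$
This condition holds for strong limits of smooth maps. They proved that the singular set has zero codimension-two Hausdorff measure, and asked whether its codimension is at least four [BT, Remark 1.3].

The best results on these questions were the following.

* Chen and Li [CL] found a singular homogeneous solution, the cone over the minimal sphere in the double cover of the Atiyah–Hitchin manifold. Foscolo [F] and Foscolo–Trinca [FT] found such spheres in K3 surfaces. These spheres are homologically nontrivial, so their cones violate (1).
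* Li and Zhu [LZ] excluded the cones of [CL, F] as tangent maps, using their homotopical nontriviality.
* Singularity formation was ruled out for flat targets [HNS], for the Atiyah–Hitchin manifold [E], and, under smallness assumptions, for certain cotangent bundles [AB].

Rzemieniecki's recent theorem on the non-genericity of bubbling [R] assumes that no singularities form.

### New results

**Theorem A.** *There exist a compact simply connected hyperkähler manifold $N$ of real dimension 12, a smooth Fueter map $u:\mathbb R^3\to N$, and a smooth, nonconstant, null-homotopic map $\phi:S^2\to N$ such that, as $\lambda\to\infty$,*
$$u(\lambda x)\longrightarrow \phi(x/|x|)$$
*in $C^\infty_{\rm loc}(\mathbb R^3\setminus0)$ and strongly in $W^{1,2}_{\rm loc}(\mathbb R^3)$.*

**Corollary B.** *On flat $\mathbb H$, and on the compact hyper-Hermitian Hopf surface $(\mathbb H\setminus0)/2^{\mathbb Z}$, there are triholomorphic maps to $N$ that satisfy (1) and have a singular set of codimension exactly three. Locally they are strong $W^{1,2}$ limits of smooth triholomorphic maps.*

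**Corollary C.** *There are a fixed smooth function $H$ on $T^3\times(N\times N)$ and smooth null-homotopic solutions $u_l:T^3\to N\times N$ of $\mathfrak Fu=\nabla H(u)$ with bounded energy, for which $\Gamma$ is empty and the limit has exactly one non-removable singularity.*

We make no claim about four-dimensional targets or generic $H$.

### Method

Our problem is related to the dichotomy used by Asselle and Brilleslijper [AB], following Esfahani [E]. If the Kähler forms vanish on spheres, there is no bubbling, and compactness can fail only through a null-homotopic triholomorphic sphere. They exclude this sphere by an energy threshold.

We instead find a target with exact Kähler forms in which the Atiyah–Hitchin sphere bounds a ball, and we parametrize that ball by an explicit Fueter map (§2). This map survives small deformations of the target (§3). We then show that the relevant region of the target is a limit of regions in compact moduli spaces of instantons on four-tori (§§4–5).

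The centre of the ball corresponds to a spherically symmetric $SU(3)$ monopole, as in [BW]. The compact moduli spaces use 't Hooft's twisted bundles [tH] and the view of monopoles as fractional instantons [KvB]. The gluing follows Taubes's method [DK].

Throughout, $b\in\{1,2,3\}$ and $\mu,\nu\in\{0,1,2,3\}$.

## 2. An explicit entire Fueter map

### 2.1 The model target

Let $\tau_0=1,\tau_1,\tau_2,\tau_3$ be the quaternion units and put $e_b=\tau_b/2$, so that $[e_1,e_2]=e_3$. Let $\mathbb B=\mathbb H\otimes_{\mathbb R}\mathbb C=M_2(\mathbb C)$, with Hermitian product $(v,w)=\frac12\operatorname{tr}(vw^*)$. Then $|e_b|^2=\frac14$ and $\mathfrak u(2)=\operatorname{Im}\mathbb H\oplus i\mathbb R$.

Put $\sigma=s+1$ on $[-1,0)$ and $\sigma=s-1$ on $(0,1]$. Consider pairs $(T,q)$ with $q\in\mathbb B$ and $T=\sum T_\mu\otimes\tau_\mu$. The $T_\mu$ are $\mathfrak u(2)$-valued, and $T_0$ and $T_b-e_b/\sigma$ are smooth up to the ends of each half-interval. Impose Nahm's equations with a jump,
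$$T_1'+[T_0,T_1]+[T_2,T_3]+\tfrac12q^*\tau_1q\,\delta_0=0\quad\text{and cyclic permutations}.\tag{2}$$
Continuous, piecewise smooth gauge transformations equal to $1$ at $s=\pm1$ act freely. The infinitesimal action is
$$X_\xi=(-\xi'+[\xi,T_0],\ [\xi,T_b],\ -q\,\xi(0)).$$
Use the metric $\int\sum|\delta T_\mu|^2ds+|\delta q|^2$. Let $I_b$ be left multiplication by $\tau_b$ on $q$ and on the factor $\mathbb H$ of $T$, and put $\omega_b=g(I_b\cdot,\cdot)$.

The quotient $M$ is the standard moduli space of Nahm data for $SU(3)$ monopoles of charge $(2,2)$. It is a smooth hyperkähler quotient [HM, Bi]. Its tangent space consists of the *harmonic* vectors, those orthogonal to all $X_\xi$ and $I_bX_\xi$. The orthogonal projection $\Pi$ onto harmonic vectors is $\mathbb H$-linear.

At $\sigma=0$, the first-order system for harmonic vectors has exponents $1$ and $-2$ on $\mathfrak{su}(2)\otimes\mathbb H$, with multiplicities 8 and 4. It has exponent $0$ on the centre. Including $\delta q$ and the jump conditions gives $\dim M=12+12+8-16=16$.

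We use the following isometries of $M$.

* **Rotations.** $Sp(1)$ acts by simultaneous conjugation on $\mathbb B$ and $\mathbb H$. It rotates the $\omega_b$, so these forms are exact.
* **Translations.** The maps $T_\mu\mapsto T_\mu+ic_\mu$ are generated by Killing fields dual to closed forms. These fields are therefore parallel. They span a quaternionic distribution $\mathcal V$ of rank four.
* **A circle action.** This is $q\mapsto e^{i\theta}q$, with Killing field $K\perp\mathcal V$.
* **Two triholomorphic involutions.** These are $\varrho:(T(s),q)\mapsto(-T(-s),q)$ and the conjugation $i\mapsto-i$ of $\mathbb B$.

### 2.2 The map

Identify $y\in\mathbb R^3$ with $\sum y_be_b$, and let $a\le\pi/2$ be its Euclidean length. Define $Y(y)$ by
$$T_0=-y,\qquad T_b=a\cot(a\sigma)\,e_b+[y,e_b],\qquad q=\sqrt{2a\cot a}.$$
This solves (2), because $c=a\cot(a\sigma)$ satisfies $c'+c^2+a^2=0$ and jumps by $-q^2$ at $s=0$.

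The points $[Y(y)]$ lie in one component $M_8$ of the fixed set of conjugation. This is a totally geodesic hyperkähler submanifold of dimension $8+8+4-12=8$.

Put
$$h(a)=\frac{2\cos a\,(\sin a-a\cos a)}{a-\sin a\cos a}=\frac{2a\sin^2a}{a-\sin a\cos a}-2 .$$
Write $r=|x|=e^t$, and use a dot for $d/dt$. Let $a(r)$ solve
$$\dot a=a\,h(a),\qquad a(r)/r\to1\ \text{ as }r\to0 .$$
The function $h$ is even and analytic, $h(0)=1$, and $h>0$ on $[0,\pi/2)$. At $\pi/2$, the function $ah$ vanishes with derivative $-2$. Hence $a$ is odd and analytic near $r=0$ and increases to $\pi/2$. Near infinity, $\pi/2-a$ is an analytic function of $r^{-2}$ with a simple zero.

**Proposition 1.** *The map $u_0(x)=[Y(a(r)x/r)]$ is a smooth Fueter map $\mathbb R^3\to M_8$. With $1/r$ as boundary coordinate, it extends to a smooth immersion of the closed ball.*

We denote its boundary value by $\phi_0$.

*Proof.* The map is smooth and equivariant, so it suffices to work on the positive $x_1$-axis.

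**Isotropy.** Write $TM_8\otimes\mathbb C=\mathbb C^2\otimes E$, with the $I_b$ acting on $\mathbb C^2$. At $[Y(0)]$, the space $E$ is a four-dimensional representation of $Sp(1)$ on which $-1$ acts by $-1$.

An invariant tangent vector at this point has $\delta T_0=0$, $\delta T_b=\lambda(s)e_b$ and $\delta q\in\mathbb R$. The linearized equation is $\lambda'+2\lambda/\sigma=0$. Boundedness gives $\lambda=0$, and the jump condition then gives $\delta q=0$. So $E$ has no summand of spin $1/2$, and it is irreducible of spin $3/2$. Along the axis, the subspace of $TM_8$ fixed by axial rotations is therefore two-dimensional.

**The radial derivative.** Describe axially symmetric data by $(t_0,t_1,z,q)$, where
$$T_0=t_0e_1,\quad T_1=t_1e_1,\quad T_2=(\operatorname{Re}z)e_2+(\operatorname{Im}z)e_3,\quad T_3=[e_1,T_2].$$
For $Y(ae_1)$ we have $z=ae^{ia\sigma}/\sin(a\sigma)$. Put
$$p(a)=1-a\cot a,\qquad \zeta=p(a\sigma)/a,\qquad \eta=\operatorname{sgn}(\sigma)\,p(a\sigma)/p(a).$$
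Both $\zeta$ and $\eta$ solve $v''=2|z|^2v$ on each half-interval. In these coordinates,
$$Z:=\partial_aY+X_{(\eta-\sigma)e_1}=\big(-\eta',\,-\zeta',\,(\zeta+i\eta)z,\,\partial_aq\big).$$
Since $\eta'$ is continuous at $s=0$, integration by parts shows that $Z\perp X_{\xi e_1}$ for real functions $\xi$. By symmetry $Z$ is orthogonal to all gauge directions, so it is harmonic.

Integrate by parts again, and use $ap'=a^2+p^2-p$ and $ap/(1-p)=\tan a-a$. This gives
$$|Z|^2=\frac12\Big(\frac{ap'}p+\frac{pp'}a\Big)+\frac{p'^2}{2(1-p)}=\frac{p'}2\,\frac d{da}\log(\tan a-a)=\frac1{h(a)} .$$

**The equation.** The derivatives of $Y$ in the directions $e_2,e_3$ have $\delta q=0$. Their $T$-components are
$$L_2=(-e_2,-e_3,0,e_1),\qquad L_3=(-e_3,e_2,-e_1,0).$$
Put $U_b=r\partial_bu_0$. Then $U_1=\dot aZ$, $U_2=a\Pi L_2$ and $U_3=a\Pi L_3$. The Fueter equation reads $U_1=I_3U_2-I_2U_3$. Now
$$W:=I_3L_2-I_2L_3=(-2e_1,0,0,0).$$
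The vector $\Pi W$ is axially symmetric, so it lies in the span of $Z$ and $I_1Z$. We have $\langle W,Z\rangle=\frac12\int\eta'=1$. Also $\langle W,I_1Z\rangle=0$, because $\zeta'$ is odd. Thus $\Pi W=hZ$, and the Fueter equation is exactly $\dot a=ah$.

**The extension.** Both $a$ and $q$ are smooth in $1/r$, so $u_0$ extends smoothly. We have
$$f:=|U_1|=a\sqrt h,\qquad \omega_1(U_2,U_3)=a^2\omega_1(L_2,L_3)=-a^2/2.\tag{3}$$
By symmetry $U_1$ is orthogonal to $U_2$ and $U_3$. Moreover $f/r\to1$ at zero, and $rf$ has a positive limit at infinity. So the extension is an immersion. ∎

Since $M$ contains no holomorphic spheres, this already shows that their absence does not prevent singularity formation.

## 3. Stability of the model

Along $M_8$ there is a parallel quaternionic splitting $TM=TM_8\oplus\mathcal N\oplus\mathcal V$, where $\mathcal N$ has rank four. The field $K$ is a rotation-invariant section of $\mathcal N$, nonzero where $q\ne0$. Hence $\mathcal N\otimes\mathbb C=\mathbb C^2\otimes E'$, where $E'$ has spin $1/2$ at the origin.

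Let $M'\supset M_8$ be the 12-dimensional leaf of $\mathcal V^\perp$. The linearization of $\mathfrak F$ at $u_0:\mathbb R^3\to M'$ is $D=\sum I_b\nabla_b$, the Euclidean Dirac operator twisted by $E\oplus E'$. With $\chi=r\psi$, the equation $D\psi=0$ becomes
$$\nabla_t\chi=S_t\chi .$$
Here $S_t$ is the twisted Dirac operator of the unit sphere. At $(1,0,0)$ it equals $1+I_3\nabla_2-I_2\nabla_3$. It has a limit $S_\infty$ as $t\to\infty$.

**Proposition 2.**

(a) *The squares of the eigenvalues of $S_\infty$ are even integers.*

(b) *Every smooth solution of $D\psi=0$ on $\mathbb R^3$ with $\psi=O(r^{-3/2})$ is zero.*

The proof uses a positivity property of Jacobi matrices; compare [FO].

**Lemma 3.** *Let $S(t)$ be a continuous family of real symmetric tridiagonal matrices with nonnegative off-diagonal entries and limits $S_\pm$ at $\pm\infty$. Suppose that the entries of $S_-$ adjacent to the diagonal are positive. If $S_-$ has $d$ positive eigenvalues and $S_+$ has at least $d$ nonnegative eigenvalues, then no nonzero solution of $\dot v=Sv$ decays exponentially at both ends.*

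*Proof.* The solutions that decay exponentially at $-\infty$ form a $d$-dimensional space, which tends to the positive spectral subspace of $S_-$. We may assume $d\geq1$. Let $v_1,\dots,v_d$ be any basis, and put $\pi=v_1\wedge\dots\wedge v_d$.

Then $\dot\pi=S^{[d]}\pi$, where the induced matrix $S^{[d]}$ has nonnegative off-diagonal entries in the standard basis. The matrix $S_-^{[d]}$ is irreducible, and the line through $\pi$ tends to its top eigenline. By Perron–Frobenius, after a change of sign all entries of $\pi$ are positive near $-\infty$. They then stay positive for all $t$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $S_+$. Multiply the off-diagonal entries of $S_+^{[d]}$ by $1-\varepsilon$ and subtract $\varepsilon$ from the diagonal. The result is an entrywise lower bound for $S^{[d]}(t)$ for large $t$. By comparison, and letting $\varepsilon\to0$, the exponential growth rate of $\pi$ is at least $\lambda_1+\dots+\lambda_d$.

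The growth rate of $v_2\wedge\dots\wedge v_d$ is at most $\lambda_1+\dots+\lambda_{d-1}$. So $v_1$ has growth rate at least $\lambda_d\ge0$. ∎

*Proof of Proposition 2.* **Separation of variables.** Use radial parallel transport. Over $S^2$, the bundle $E$ is a sum of homogeneous line bundles of weights $m=\pm\frac12,\pm\frac32$. So $\mathbb C^2\otimes E$ is a sum of line bundles $\ell(m,l)$ of total weight $l=m\pm\frac12$. The sections of $\ell(m,l)$ contain each integer spin $j\ge|l|$ once.

The connection on $E$ is the sum of the homogeneous connections and an invariant 1-form. Hence $S_t=S^0+w(t)$, where:

* $S^0$ is the Dirac operator twisted by the homogeneous line bundles. In spin $j$ it couples $\ell(m,m+\frac12)$ with $\ell(m,m-\frac12)$, with the standard coefficient $s_m=\sqrt{(j+\frac12)^2-m^2}$.
* $w(t)$ is an invariant Hermitian endomorphism that reverses chirality. It can only couple $\ell(l+\frac12,l)$ with $\ell(l-\frac12,l)$. Its coefficient $w_l(t)$ is independent of $j$.

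In spin $j$, therefore, $S_t$ is the weighted adjacency matrix of the part $|l|\le j$ of the path
$$\ell(\tfrac32,2)\overset{s_{3/2}}{\longleftrightarrow}\ell(\tfrac32,1)\overset{w_1}{\longleftrightarrow}\ell(\tfrac12,1)\overset{s_{1/2}}{\longleftrightarrow}\ell(\tfrac12,0)\overset{w_0}{\longleftrightarrow}\ell(-\tfrac12,0)\longleftrightarrow\cdots\longleftrightarrow\ell(-\tfrac32,-2).$$
For $E'$ only the four middle vertices occur, with a middle coefficient $w_0'$.

**The coefficients.** On the axis put $\Theta=\frac12(U_2+I_1U_3)$ and $k=|\Theta|$. The Fueter equation gives
$$U_2=\Theta-\tfrac12I_3U_1,\qquad U_3=-I_1\Theta+\tfrac12I_2U_1 .$$
Let $J$ generate the axial rotations. The operator $I_1J$ has eigenvalues $0,1,-1$ on $U_1,\Theta,I_3U_1$ respectively. So $\Theta\perp\mathbb HU_1$, and $\Theta$ lies in the part $m=\pm\frac32$. By (3),
$$k^2=\frac{a^2}2+\frac{f^2}4=\frac{a^3\sin^2a}{2Q(a)},\qquad Q(a)=a-\sin a\cos a=2\int_0^a\sin^2 .$$
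Concavity of the sine gives $Q'/Q\le3/a$. Thus $\frac d{da}\log k^2\ge2\cot a$, and so $\dot k>0$.

The $I_1$-complex lines through $U_1$, $\Theta$ and $K$ are eigenspaces of $I_1J$ in $TM_8$ or $\mathcal N$. They are therefore parallel along the axis. Note that $\varrho\,u_0(x)=u_0(-x)$, and compose $\varrho$ with rotation by $\pi$ about the third axis. This isometry fixes the image of the first axis, fixes $U_1,\Theta,K$, and anticommutes with $I_1$. Hence $U_1/f$, $\Theta/k$ and $K/|K|$ are parallel along the axis.

Now use three known solutions of $D\psi=0$. The fields $r\partial_ru_0$ and $K$ have spin 0. The fields $\partial_bu_0$ have spin 1, and their components at $\ell(\pm\frac32,\pm1)$ and $\ell(\pm\frac12,\pm1)$ are proportional to $k$ and $f/2$. Substitution gives, up to constant phases,
$$w_0=1+\dot f/f,\qquad w_0'=1+\tfrac d{dt}\log|K|,\qquad w_{\pm1}=2\dot k/f>0 .$$
Since the graph is a path, a constant diagonal change of basis removes the phases.

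As $t\to-\infty$, these coefficients tend to $2$, $1$ and $\sqrt3$. At infinity, $f$ and $|K|=q\,|\Pi(0,i)|$ are smooth functions of $1/r$ with simple zeros, while $\dot k=O(r^{-2})$. So all three coefficients tend to zero, and $S_\infty=S^0$. The squared eigenvalues of $S^0$ are $j(j+1)$ and $(j-1)(j+2)$. This proves (a).

**Vanishing.** Each path is symmetric under reversal, so we may split solutions into even and odd parts. This gives real tridiagonal systems whose only possible nonzero diagonal entry is the last one.

| Size | Off-diagonal entries | Spectrum at $+\infty$ | Positive eigenvalues at $-\infty$ |
|---|---|---|---|
| 4 | $s_{3/2},\,w_1,\,s_{1/2}$ | $\pm s_{3/2},\,\pm s_{1/2}$ | at most 2 |
| 3 | $w_1,\,s_{1/2}$ | $0,\,\pm s_{1/2}$ | at most 2 |
| 2 | $s_{1/2}$ | $\pm s_{1/2}$ | at most 1 |
| 1 | none | $0$ | at most 1 |

For the last column, note that the quadratic form vanishes on the first basis vector in sizes 2 and 3. In size 4 it vanishes on the span of the first and third.

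If $\psi$ is as in (b), then $\chi=O(e^t)$ at $-\infty$ and $\chi=O(e^{-t/2})$ at $+\infty$. By Lemma 3, every component of $\chi$ vanishes. ∎

The immersed ball of Proposition 1 has trivial normal bundle. So it factors through a bounded convex open set $\Omega'\subset\mathbb R^{12}$, equipped with a local diffeomorphism to $M'$ defined near $\overline{\Omega'}$. Pull the hyperkähler structure back to $\Omega'$, and regard $u_0$ as a map with relatively compact image in $\Omega'$.

**Proposition 4.** *Let $(I^n_b)$ be hyperkähler triples on $\Omega'$ converging to $(I_b)$ in $C^\infty_{\rm loc}$. For large $n$ there are a smooth $I^n$-Fueter map $u:\mathbb R^3\to\Omega'$ and a smooth nonconstant map $\phi_n:S^2\to\Omega'$ with*
$$|u-\phi_n(x/r)|+r\,|d(u-\phi_n(x/r))|=O(r^{-1/2}).\tag{4}$$

*Proof.* Write $\mathfrak F_n$ for the Fueter operator of $I^n$, and extend maps on $S^2$ homogeneously. The equation $\mathfrak F\phi=0$ on $S^2$ has linearization $S_\infty-1$ at $\phi_0$, up to a bundle automorphism. This is invertible by Proposition 2(a). The implicit function theorem gives $\phi_n\to\phi_0$ smoothly, with $\mathfrak F_n\phi_n=0$.

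Let $C^{k,1/2}_\delta$ denote the usual weighted Hölder space on $\mathbb R^3$ with growth $r^\delta$. By the Fredholm theory for conical ends [LM, MP], the operator
$$D:C^{1,1/2}_\delta\to C^{0,1/2}_{\delta-1}$$
is Fredholm if $\delta+1\notin\operatorname{spec}S_\infty$. Its cokernel is dual to the space of solutions of order $O(r^{-2-\delta})$. By Proposition 2, it is onto for $\delta=-\frac12$.

Put $\tilde u_n=u_0+\eta(\phi_n-\phi_0)$, where the cutoff $\eta$ is zero near the origin and one near infinity. Write $v=u_0-\phi_0=O(r^{-1})$. Near infinity,
$$\mathfrak F_n\tilde u_n=[\mathfrak F_n(\phi_n+v)-\mathfrak F_n\phi_n]-[\mathfrak F(\phi_0+v)-\mathfrak F\phi_0]=o(1)\,O(r^{-2}).$$
So $\mathfrak F_n\tilde u_n\to0$ in $C^{0,1/2}_{-3/2}$.

Near $\psi=0$, the maps $\psi\mapsto\mathfrak F_n(\tilde u_n+\psi)$ between these weighted spaces have uniformly bounded second derivatives. Their first derivatives at zero converge to $D$ in norm. The implicit function theorem gives solutions $\psi_n\to0$, which are smooth by elliptic regularity. ∎

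## 4. From Nahm data to monopoles

Let $\Omega$ be the product of $\Omega'$ with a ball in $\mathbb R^4$. Translations give a local diffeomorphism $\Omega\to M$. Choose representatives $(T,q)$ depending smoothly on $p$ near $\overline\Omega$, with value $Y(\frac\pi2e_1)$ at a base point $p_0$. In particular $q=0$ at $p_0$.

Put $\beta=2\pi/5$ and $S^1=\mathbb R/\beta\mathbb Z$. Use coordinates $(x_0,x)$ on $S^1\times\mathbb R^3$, and let $\rho=1+|x|$. The $I_b$ act on vectors and 1-forms by left multiplication on $\mathbb R^4=\mathbb H$.

In this section, $O(\rho^{-k})$ denotes a bound, uniform in $p$, that also holds for each derivative in $(p,x_0,x)$.

For $j=-1,0,1$, let $A^j$ be the Dirac monopole. This is the $x_0$-invariant abelian anti-self-dual (ASD) connection on $\{x\neq0\}$ with $dx_0$-component $ij(1-1/|x|)$.

**Proposition 5.** *There is a smooth family $A_p$, $p\in\Omega$, of ASD $U(3)$ connections on $S^1\times\mathbb R^3$ with the following properties.*

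(a) *Outside a compact set, $A_p=\bigoplus A^j+\theta_p$ with $\theta_p=O(\rho^{-2})$. The curvature of $A_{p_0}$ is trace-free, and $\int|F|^2=16\pi\beta$ for the norm $-\operatorname{tr}\xi^2$.*

(b) *For any invariant inner product on $\mathfrak u(3)$, the forms*
$$\omega_b^\infty(X,X')=\int_{S^1\times\mathbb R^3}\langle I_b\,\partial_XA,\partial_{X'}A\rangle$$
*are the Kähler forms of a hyperkähler metric $g^\infty$ on $\Omega$. It has the same complex structures and the same Levi-Civita connection as $g$.*

*Proof.* **The Nahm transform.** For $v\in H^1_0((-1,1);\mathbb B)$ put
$$\nabla_0v=v'-vT_0+ix_0v,\qquad\nabla_bv=-vT_b+ix_bv,$$
$$\mathcal Dv=\Big(\sum\bar\tau_\mu\nabla_\mu v,\ \sqrt2\,(v(0),q)\Big)\in L^2\oplus\mathbb C .$$
Equation (2) and the identity $\sum\tau_bw\tau_b=w-2\operatorname{tr}w$ give
$$\Delta v:=\mathcal D^*\mathcal Dv=-\sum\nabla_\mu^2v+\tfrac12\delta_0\,vq^*q .$$
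In particular $\Delta$ commutes with left multiplication by $\mathbb H$.

The $e_b$ have no common eigenvector. Hence $\sum_b|\nabla_bv|^2\ge c|x|^2|v|^2-C|v|^2$. Together with the Poincaré and Hardy inequalities, this gives, for bounded $x_0$,
$$\|\mathcal Dv\|^2\asymp\|v\|_\rho^2:=\|v'\|^2+\rho^2\|v\|^2 .$$
Put $G=\Delta^{-1}$ and $P=1-\mathcal DG\mathcal D^*$. The bundle $\operatorname{im}P$ over $\Omega\times\mathbb R^4$ carries the projected connection, with curvature
$$F=P\,d\mathcal D\wedge G\,d\mathcal D^*P.\tag{5}$$

If $X$ is harmonic or tangent to $\mathbb R^4$, then $\partial_{I_bX}\mathcal D=(\partial_X\mathcal D)\bar\tau_b$. So (5) is invariant under each $I_b$ on such vectors. This has two consequences. The connection is ASD along $\mathbb R^4$, and the map
$$X\mapsto\alpha_X:=\sum F(X,\partial_\mu)\,dx_\mu$$
is $\mathbb H$-linear on harmonic vectors.

Multiplication by $e^{-ix_0s}$ lifts translation in $x_0$, so the construction descends to $S^1\times\mathbb R^3$.

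At $p_0$ the connection is the sum of a trivial line bundle and the usual $SU(2)$ monopole of charge two, with asymptotic Higgs eigenvalues $\pm i$ [H]. So the rank is three. The standard energy formula and asymptotics of $SU(2)$ monopoles [JT, H] give (a) at $p_0$.

**Decay.** We have $|v(0)|\le C\rho^{-1/2}\|v\|_\rho$. So derivatives of $\mathcal D$ have norm $O(\rho^{-1/2})$ with respect to $\|\cdot\|_\rho$. It follows that $P=O(1)$, and that $F(X,X')=O(\rho^{-1})$ for $X,X'\in T\Omega$. As operators on $L^2$,
$$G=O(\rho^{-2}),\qquad \mathrm{ev}_0\,G=O(\rho^{-3/2}),\qquad\partial_sG=O(\rho^{-1}),$$
where $\mathrm{ev}_0$ is evaluation at $s=0$.

Let $\kappa=1-s^2$, and let $\mathrm{pr}$ be the projection to $L^2$. Suppose $(\psi,c)\in\ker\mathcal D^*$, and extend $\kappa\psi$ by zero to $\mathbb R$. It satisfies
$$\mathcal D_{\rm fl}^*(\kappa\psi)=C_p\psi-\sqrt2\,c\,q\,\delta_0 .$$
Here $\mathcal D_{\rm fl}$ is the constant-coefficient differential operator with $T=0$, and $C_p$ is a bounded multiplication operator independent of $(x_0,x)$. Inverting by Fourier transform gives
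$$\kappa\,\mathrm{pr}\,P=O(\rho^{-1/2}).\tag{6}$$

We also have $\mathrm{ev}_0G=\mathrm{ev}_0G\kappa+\mathrm{ev}_0G[\Delta,\kappa]G$. The commutator is of first order with bounded coefficients. Thus $\mathrm{ev}_0\,G\,\tau_\mu\,\mathrm{pr}\,P=O(\rho^{-2})$, and (5) gives
$$F(X,\partial_\mu)=O(\rho^{-2}).$$

Identify the bundles for different $p$ by parallel transport along segments from $p_0$. Then $A_p-A_{p_0}$ is an integral of these mixed curvatures. This proves (a).

**The Kähler forms.** In this gauge, $\partial_XA=\alpha_X+d_A\xi_X$, where $\alpha_X$ is computed from the harmonic representative of $X$. The section $\xi_X$ has two contributions:

* an integral of the curvature along $\Omega$, which is $O(\rho^{-1})$;
* a term $\pm P\xi P$, where $X_\xi$ is the gauge part of the derivative of $(T,q)$.

The second tends to zero at infinity by (6), since $|\xi|\le C\kappa$. Both $\alpha_X$ and $d_A\xi_X$ solve the linearized ASD equation and decay quadratically. Integration by parts therefore gives $\omega^\infty_b=g^\infty(I_b\cdot,\cdot)$, where
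$$g^\infty(X,X')=\int\langle\alpha_X,\alpha_{X'}\rangle .$$

The forms $\omega_b^\infty$ are closed, being pullbacks of constant forms on $L^2$. So $g+g^\infty$ is hyperkähler for the triple $(I_b)$. A torsion-free connection preserving this triple is unique (Obata). Hence $g^\infty$ is parallel for $g$, and it remains only to prove that it is nondegenerate at $p_0$.

**Nondegeneracy.** At $p_0$ we have $P=P'\oplus1$. A harmonic vector is a pair $X=(\delta T,\delta q)$, where $\delta q$ is arbitrary and $\delta T$ is tangent to the Nahm moduli space of $SU(2)$ two-monopoles.

Suppose $\alpha_X=0$. Its off-diagonal block gives $P'\bar\tau_\mu G(\delta_0\delta q)=0$ for all $\mu$. Differentiating $G=\Delta^{-1}$ twice gives the identity of Corrigan and Goddard [CG]:
$$\sum_\mu\partial_\mu^2G=-8\,G\Big(1+\sum_\nu\nabla_\nu G\nabla_\nu\Big)G=-2\sum_\mu G\tau_\mu P'\bar\tau_\mu G .$$
So $\langle G(\delta_0\delta q),\delta_0\delta q\rangle$, which is independent of $x_0$, is harmonic on $\mathbb R^3$. It is $O(\rho^{-1})$, so it vanishes. Since $G$ is positive, $\delta q=0$.

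By Nakajima [N], the $SU(2)$ Nahm transform is a hyperkähler isometry onto the moduli space of framed monopoles. The variation of the monopole along $X$ is pure gauge, so $X$ is tangent to the circle of framings. Thus the kernel of $X\mapsto\alpha_X$ has real dimension at most one. It is quaternionic, so it is zero. ∎

## 5. Approximation by compact hyperkähler manifolds

Use the inner product on $\mathfrak u(3)$ induced by the inclusion in $\mathfrak u(5)$ followed by trace-free projection.

**Proposition 6.** *For large $n$ there are compact hyperkähler 16-manifolds $\mathcal M_n$ and local diffeomorphisms $f_n:\Omega\to\mathcal M_n$ with $f_n^*\omega_b\to\omega_b^\infty$ in $C^\infty$.*

*Proof.* Let $L=n^3$ and $\mathbb T_n=S^1\times(\mathbb R^3/L\mathbb Z^3)$. Add to $A_p$ the flat line bundles $A^{\pm2}=d\pm2i\,dx_0$, and write $A_\infty=\bigoplus_{j=-2}^2A^j$. Constants below are independent of $n$ and $p$.

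**Step 1: approximate instantons.** On $\mathbb R^3/(5\mathbb Z\times\mathbb Z\times\mathbb Z)$, choose a function $\Psi$ that is harmonic except for poles $\mp1/|x-x_\pm|$ at $x_\pm=(\pm1,0,0)$. It exists because the total charge is zero.

The periods of $*d\Psi$ on small spheres about the poles are $\pm4\pi$. After adding a constant 2-form, all its periods lie in $2\pi\mathbb Z$. So $i$ times this form is the curvature of a unitary line bundle on the punctured torus. Pull this bundle back by $x\mapsto x/L$, and add to its connection the term
$$i\big(x_1/L+L^{-1}\Psi(x/L)\big)\,dx_0 .$$
The function $e^{5ix_0}$ is single-valued. Using it as a transition function, we obtain a connection on the five-fold cover of $\mathbb T_n$ in the $x_1$-direction, away from two circles. Its curvature is ASD up to a constant form.

Its direct image is a rank-five connection on $\mathbb T_n\setminus(S^1\times0)$. The constant form contributes a scalar, so the trace-free curvature is ASD.

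On $0<|x|\le3n$, this connection is gauge equivalent to $A_\infty+\theta'$, where $\theta'$ is diagonal. By scaling, $\theta'=O(n/L)=O(n^{-2})$, and its derivatives are $O(1/L)=O(n^{-3})$.

Use $A_p$ on $|x|\le n$ and the direct image on $|x|\ge2n$. In between use
$$A_\infty+\eta\,\theta_p+(1-\eta)\theta',$$
where $\eta$ is a cutoff at scale $n$. This defines connections $A'_p$ on a rank-five bundle $E_n\to\mathbb T_n$. Subtract a scalar 1-form so that they all induce the same connection on $\det E_n$.

From now on, $F$ denotes trace-free curvature. With all its derivatives it is bounded by a multiple of $\rho^{-2}$. Its self-dual part is supported in $n\le|x|\le2n$ and satisfies
$$F^+=O(n^{-3}),\tag{7}$$
with all derivatives, including those in $p$.

**Step 2: the moduli space.** Let $\mathcal M_n$ be the space of connections on $E_n$ with this determinant and with $F^+=0$, modulo $SU(E_n)$ gauge transformations. We use the standard theory [AHS, DK].

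The instanton number $c_2-\frac25c_1^2$ lies in $\frac15\mathbb Z$. By Chern–Weil theory, it tends to $16\pi\beta/8\pi^2=\frac45$ as $n\to\infty$. So it equals $\frac45$ for large $n$. A bubble has instanton number at least one. Uhlenbeck's theorem therefore shows that $\mathcal M_n$ is compact.

There are no reducible solutions. A parallel subbundle $E_1$ of rank $0<r_1<5$ would make $c_1(E_1)/r_1-c_1(E_n)/5$ a rational ASD class. The periods of a constant ASD form come in pairs $c\beta L$ and $-cL^2$. Since $L/\beta$ is irrational, this class must vanish. Then $c_1(E_n)$ is divisible by five. But it has degree $\pm1$ on the $(x_0,x_1)$-torus.

On a flat torus, the obstruction space is three copies of the space of parallel trace-free endomorphisms, so it vanishes. Hence $\mathcal M_n$ is smooth, of dimension
$$20\cdot\tfrac45-24(1-b_1+b^+)=16 .$$
Its $L^2$ metric is hyperkähler [I]. The Kähler forms are $\int\langle I_b\,\delta A,\delta'A\rangle$, evaluated on any solutions of the linearized equation.

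**Step 3: a uniform Sobolev inequality.** Let $\xi$ be a section of $\mathfrak{su}(E_n)$, and let $\nabla$ be induced by $A'_p$.

On the slab $L/4\le x_2\le3L/4$, the holonomy around $S^1$ has uniformly separated eigenvalues. So the off-diagonal part of $\xi$ has $L^2$ norm at most $C\|\nabla\xi\|_2$ there. The diagonal part is a function on the five-fold cover. Since $\operatorname{tr}\xi=0$, it has mean zero on each $x_1$-circle. Its norm is therefore at most $CL\|\nabla\xi\|_2$.

Kato's inequality along the $x_2$-circles now gives $\|\xi\|_2\le CL\|\nabla\xi\|_2$ on all of $\mathbb T_n$.

Let $v_1$ be the average of $|\xi|$ over $S^1$. The Sobolev inequality on $\mathbb R^3/L\mathbb Z^3$ and the Poincaré inequality on $S^1$ give
$$|\xi|=v_1+v_2,\qquad\|v_1\|_6+\|v_2\|_2\le C\|\nabla\xi\|_2.\tag{8}$$
The same holds for self-dual forms, since $\Lambda^+$ has a parallel trivialization. The difference $A'_p-A'_{p_0}$ is bounded in $L^3\cap L^\infty$. So (8) shows that the norms $\|\nabla\xi\|_2$ for different $p$ are uniformly equivalent.

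**Step 4: the linear estimate.** Define Sobolev norms using $A'_{p_0}$. On self-dual forms use the Hilbert norm
$$\|e\|_*^2=\|e\|_{H^2}^2+\sup_{\xi\neq0}\frac{\langle e,\xi\rangle^2}{\|\nabla\xi\|_2^2}.$$
By (8), $\|e\|_*\le C(\|e\|_{H^2}+\|e\|_{6/5})$. Together with (7) and Sobolev multiplication, this gives
$$\|\partial_p^kF^+\|_*\le C_kn^{-1/2},\qquad\|[\gamma\wedge\gamma']^+\|_*\le C\|\gamma\|_{H^3}\|\gamma'\|_{H^3}.\tag{9}$$
The operators $d^+_p=d^+_{A'_p}$, and their derivatives in $p$, are uniformly bounded from $H^3$ to $\|\cdot\|_*$.

We claim that they have uniformly bounded right inverses. By (7) and (8),
$$\int|F^+||\xi|^2\le C(\|F^+\|_{3/2}+\|F^+\|_\infty)\|\nabla\xi\|_2^2\le Cn^{-1}\|\nabla\xi\|_2^2 .$$
The Weitzenböck formula on $\Lambda^+$ then gives $\|d_p^*\xi\|_2\ge c\|\nabla\xi\|_2$. So we can solve $d_p^+d_p^*\xi=e$ with $\|\nabla\xi\|_2\le C\|e\|_*$. Put $\gamma=d_p^*\xi$.

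The section $d_p^*\gamma$ is a contraction of $F^+$ with $\xi$. By (8), the $L^2$ norm of $\xi$ on $|x|\le3n$ is at most $Cn\|e\|_*$. Interior estimates and (7) give $\|d_p^*\gamma\|_{H^2}\le C\|e\|_*$. The tori and connections have uniformly bounded geometry, so
$$\|\gamma\|_{H^3}\le C\big(\|d_p^+\gamma\|_{H^2}+\|d_p^*\gamma\|_{H^2}+\|\gamma\|_2\big)\le C\|e\|_* .$$
This proves the claim.

Let $\dagger$ denote the adjoint for the two fixed Hilbert norms. It follows that
$$Q_p=(d_p^+)^\dagger\big(d_p^+(d_p^+)^\dagger\big)^{-1}$$
is a right inverse of $d_p^+$, uniformly bounded together with its derivatives in $p$.

**Step 5: exact instantons.** By (9), the contraction principle solves
$$e+(Q_pe\wedge Q_pe)^+=-F^+(A'_p).$$
The form $\gamma_p=Q_pe$ and each of its derivatives in $p$ are $O(n^{-1/2})$ in $H^3$. Put $f_n(p)=[A'_p+\gamma_p]\in\mathcal M_n$.

The derivative $\partial_XA'_p$ is the trace-free part of $\eta\,\partial_XA_p$, and $\partial_XA_p=O(\rho^{-2})$ is square integrable. The formula for the Kähler forms in Step 2 therefore gives $f_n^*\omega_b\to\omega_b^\infty$ with all derivatives. The limit forms are nondegenerate and both manifolds have dimension 16. So $f_n$ is a local diffeomorphism for large $n$. ∎

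## 6. Proofs of the main results

*Proof of Theorem A.* Replace $\mathcal M_n$ by the component containing $f_n(\Omega)$. By the Cheeger–Gromoll theorem, its universal cover is $\mathbb R^{4k}\times N_n$, where $N_n$ is compact, simply connected and hyperkähler. Lift $f_n$ to this cover. The Kähler forms determine the metric and complex structures, so the pulled-back structures converge smoothly to $(g^\infty,I_b)$.

Translations of $\mathbb T_n$ give Killing fields on $\mathcal M_n$. They are represented by the harmonic forms $\iota_{\partial_\mu}F$, which are nonzero. By Bochner's theorem they are parallel, so $k\ge1$.

Pull back an orthonormal parallel frame of $\mathbb R^{4k}$. It subconverges smoothly to orthonormal parallel fields on $\Omega$. The $TM'$-component of such a field, restricted to $\phi_0$, satisfies $S_\infty\psi=\psi$. It vanishes by Proposition 2(a). Hence $k=1$ for large $n$, and the pulled-back flat distributions $\mathcal V_n$ converge to $\mathcal V$.

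Thus $\dim N_n=12$. Composing $f_n|_{\Omega'}$ with the projection to $N_n$ gives a local diffeomorphism. The complex structures it induces on $T\Omega'\cong T\Omega/\mathcal V_n$ converge to $(I_b)$.

Fix a large $n$, put $N=N_n$, and apply Proposition 4. This gives $u$ and a nonconstant $\phi$. Both factor through the convex set $\Omega'$, so $\phi$ is null-homotopic.

By (4) and elliptic regularity, $u_\lambda(x)=u(\lambda x)$ converges smoothly to $u_\infty(x)=\phi(x/|x|)$ away from the origin. Also $|du_\lambda|\le C/|x|$, which is locally square integrable. Dominated convergence gives strong convergence in $W^{1,2}_{\rm loc}$. ∎

The singularity is non-removable, since
$$\frac1r\int_{B_r}|du_\infty|^2=\int_{S^2}|d\phi|^2>0\qquad\text{for all }r>0 .$$

*Proof of Corollary B.* The map $(x_0,x)\mapsto\phi(x/|x|)$ is the strong local limit of the smooth triholomorphic maps $(x_0,x)\mapsto u(\lambda x)$. Pullbacks of 2-forms converge in $L^1_{\rm loc}$, so (1) holds. The singular set is the $x_0$-axis. The map is invariant under dilations, so it descends to the Hopf surface, where it is singular along two circles. ∎

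*Proof of Corollary C.* Choose $p\in\Omega'$ and a cutoff $\eta$ supported in a coordinate ball of $T^3$ and equal to one near its centre. For $\lambda\le\infty$, let $v_\lambda:T^3\to N$ be the image of $\eta u_\lambda+(1-\eta)p$, formed in $\Omega'$.

For finite $\lambda$ these maps are smooth and null-homotopic, and they converge strongly to $v_\infty$. The error $\mathfrak Fv_\lambda$ vanishes near the centre and converges smoothly. Define
$$H_\lambda(x,z)=\zeta\big(\operatorname{dist}(z,v_\lambda(x))\big)\,\big\langle\mathfrak Fv_\lambda(x),\exp^{-1}_{v_\lambda(x)}z\big\rangle ,$$
where $\zeta$ equals one near zero and is supported below the injectivity radius. Then $\mathfrak Fv_\lambda=\nabla H_\lambda(v_\lambda)$, and $H_\lambda\to H_\infty$ in $C^\infty(T^3\times N)$.

Choose a convergent sequence $z_l\in N$ and functions $b_l$ with disjoint supports, with $b_l=1$ near $z_l$. If $\lambda_l\to\infty$ fast enough, then
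$$H(x,z,z')=H_\infty(x,z)+\sum_lb_l(z')\,(H_{\lambda_l}-H_\infty)(x,z)$$
is smooth. The maps $u_l=(v_{\lambda_l},z_l)$ solve $\mathfrak Fu=\nabla H(u)$. They converge strongly in $W^{1,2}$, so $\Gamma=\emptyset$, and the limit is singular exactly at the centre of the ball. ∎
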